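\documentclass[reqno,11pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\allowdisplaybreaks[1]

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\al}{\alpha}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\cG}{\mathcal G}
\newcommand{\cU}{\mathcal U}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cK}{\mathcal K}
\newcommand{\cX}{\mathcal X}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cI}{\mathcal I}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}

\begin{document}

\title[$H$-surfaces with a shrinking boundary]{Limit configurations of $H$-surfaces with a shrinking boundary and bubbles of integer multiplicity}
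\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study sequences of solutions of the system
$$\Delta X=2X_x\wedge X_y\;\hbox{ in } D,\qquad X=\gamma\;\hbox{ on }\partial D,$$
where $D$ is the unit disc, the energy stays bounded and $\gamma\to0$. Brezis and Coron proved in 1985 that a nontrivial limit of the images is a finite connected union of unit spheres containing the origin, and they asked whether every such union occurs. We show that it does, for immersed discs of constant mean curvature spanning analytic Jordan curves. We also show that, if $k$ spheres are needed to link some sphere of the limit to the origin, then the area of such discs is asymptotically at least $4\pi k(2k-1)$. This bound is attained for every $k$. The building blocks are the nonradial solutions of the Liouville equation with a singular source of integer multiplicity.

\medskip
\noindent{\bf Mathematics Subject Classification 2020:} 35B44, 35J57, 53A10

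\noindent{\bf Keywords:} $H$-system, Plateau problem, bubble towers, singular Liouville equation, loop groups
\end{abstract}

\maketitle

\section{Introduction}

Let $D$ be the unit disc of $\R^2\simeq\C$, with variable $z=x+iy$. This paper deals with maps $X:D\to\R^3$ which solve the $H$-system
\beq\label{eq}
\Delta X=2X_x\wedge X_y\;\hbox{ in } D,\qquad X=\gamma\;\hbox{ on }\partial D .
\eeq
A solution is called \emph{conformal} if
\beq\label{conf}
|X_x|^2-|X_y|^2=\langle X_x,X_y\rangle=0 .
\eeq
A nonconstant conformal solution parametrizes a possibly branched surface of mean curvature one, whose area is $\Area(X)=\frac12\int|\nabla X|^2$.

Problem \eqref{eq}--\eqref{conf} is the Plateau problem for a soap film under constant pressure. A small Jordan curve spans a small solution (\cite{hil}) and a large one (\cite{bc1}, \cite{str}). For $\gamma=0$, on the other hand, \eqref{eq} has only the trivial solution (\cite{wen}). Large solutions must therefore blow up when their boundary shrinks to a point.

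The blow-up was described by Brezis and Coron in \cite{bc2}. Let $X_n$ solve \eqref{eq} with data $\gamma_n$, and assume that
\beq\label{hyp}
\sup_n\int_D|\nabla X_n|^2<\infty,\qquad \gamma_n\to0\;\hbox{ in }H^{1/2}(\partial D)\cap L^\infty(\partial D).
\eeq
Then, along a subsequence,
\beq\label{BC}
X_n-\sum_{l}\omega^l\Big(\frac{\cdot-a_n^l}{\epsilon_n^l}\Big)\to0\quad\hbox{ in }H^1(D)\cap L^\infty(D).
\eeq
The sum is finite, and each $\omega^l$ is a conformal branched covering of a unit sphere by $\hat\C=\C\cup\{\infty\}$ with $\omega^l(\infty)=0$. Moreover ${\rm dist}(a_n^l,\partial D)/\epsilon_n^l\to\infty$, and for $l\neq h$
$$\frac{\epsilon_n^l}{\epsilon_n^h}+\frac{\epsilon_n^h}{\epsilon_n^l}+\frac{|a_n^l-a_n^h|}{\epsilon_n^l+\epsilon_n^h}\to\infty.$$
Consequently the images of $X_n$ converge in the Hausdorff distance either to $\{0\}$ or to a \emph{configuration}, by which we mean a finite connected union of unit spheres that contains the origin.

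In the same paper Brezis and Coron raised the converse question: can an arbitrary configuration be obtained from suitable curves shrinking to a point? The asymptotics of the large solution were refined in \cite{iso}. Chanillo and Malchiodi \cite{cm} answered the question for the Dirichlet problem \eqref{eq} when \emph{all} the spheres pass through the origin, by placing bubbles of degree one at distinct points. More recently, bubbles of degree two at distinct points were constructed in \cite{fwzz}, and their spheres again contain the origin. To our knowledge, no configuration with a sphere that misses the origin has been shown to occur.

Such a sphere can only be produced by a bubble which sits on top of another one. To see what is involved, take a conformal immersion with constant Hopf differential. Then $u=\log|\nabla X|^2$ solves the sinh-Poisson equation
$$-\Delta u=e^u-64\e^4e^{-u}$$
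for a constant $\e$. For small $\e$, Grossi and Pistoia \cite{gp} found towers in which the two exponentials concentrate alternately. The profiles are radial solutions of
\beq\label{limit}
-\Delta w=|z|^{2(\al-1)}e^w\;\hbox{ in }\R^2,\qquad\int_{\R^2}|z|^{2(\al-1)}e^w<\infty,
\eeq
with $\al=1,3,5,\dots$. Geometrically, radial profiles give only straight rows of tangent spheres. However, since $\al$ is an integer, \eqref{limit} has the larger family of solutions (\cite{pt})
\beq\label{bubble}
w^\al_{\de,b}(z)=\log\frac{8\al^2\de^{2\al}}{(\de^{2\al}+|z^\al-b|^2)^2},\qquad\de>0,\ b\in\C .
\eeq

Our starting point is the idea of D'Aprile \cite{dap}, who treated the Liouville equation with a source of integer multiplicity by keeping $b$ in the ansatz and selecting it at the end. In our problem $b$ has a geometric meaning. The bubble \eqref{bubble} is the energy density of an $\al$-fold covering of the sphere, and the angle $\vartheta$ between its two branch values satisfies $|b|=\de^\al\cot(\vartheta/2)$. One free parameter $b$ in each layer of a tower is exactly what is needed to choose where the next sphere is attached, and at which angle.

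We now state the results. A \emph{chain} is a list $(S_1,\dots,S_k)$ of unit spheres, repetitions being allowed, such that $S_i\cap S_{i+1}\neq\emptyset$ for $i<k$ and $0\in S_k$. A configuration of $m$ spheres is the union of a chain with $k=2m-1$: it suffices to walk around a spanning tree of its intersection graph.

\begin{thm}\label{th1}
Let $\cS$ be any configuration, and write it as the union of a chain $(S_1,\dots,S_k)$. There are real-analytic immersions $X_n:\overline D\to\R^3$ satisfying \eqref{eq}--\eqref{conf} such that
\begin{enumerate}
\item[(i)] $X_n|_{\partial D}$ parametrizes a Jordan curve and tends to $0$ in $C^\infty(\partial D)$;
\item[(ii)] $X_n(\overline D)\to\cS$ in the Hausdorff distance;
\item[(iii)] $\Area(X_n)\to4\pi k(2k-1)$.
\end{enumerate}
\end{thm}

This answers the question of Brezis and Coron, both for the Plateau problem and for the Dirichlet problem. In the Dirichlet problem neither the domain nor the blow-up point is restricted.

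\begin{cor}\label{cor1}
Let $\Omega\subset\R^2$ be a smooth bounded domain, let $z_0\in\Omega$ and let $\cS$ be a configuration. There are solutions $X_n$ of $\Delta X=2X_x\wedge X_y$ in $\Omega$, with bounded energy, such that $X_n\to0$ in $C^\infty_{loc}(\overline\Omega\setminus\{z_0\})$ and $X_n(\overline\Omega)\to\cS$.
\end{cor}

In our solutions the sphere $S_i$ is covered $4i-3$ times. The next theorem shows that high multiplicities cannot be avoided. The \emph{depth} of a configuration $\cS$ is the least $k$ such that every sphere of $\cS$ is the first member of a chain of at most $k$ spheres of $\cS$. Thus the configurations in \cite{cm} are those of depth one.

\begin{thm}\label{th2}
Let $X_n$ satisfy \eqref{eq}, \eqref{conf} and \eqref{hyp}, branch points being allowed. If $X_n(\overline D)$ converges to a configuration of depth $k$, then
$$\liminf_{n\to\infty}\Area(X_n)\geq4\pi k(2k-1).$$
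\end{thm}

Suppose that $\cS=S_1\cup\dots\cup S_k$, where $S_i$ meets $S_l$ exactly when $|i-l|\le1$ and only $S_k$ contains the origin. By the two theorems, the least limiting area of conformal solutions converging to $\cS$ is exactly $4\pi k(2k-1)$. In particular, $24\pi$ is the precise threshold for the appearance of a sphere that misses the origin. We do not determine the least area for every configuration, and we make no claim about Theorem \ref{th2} without \eqref{conf}.

Since no boundary datum is prescribed, we can replace the finite dimensional reduction of \cite{dap} by an exact formula, namely the loop group representation of \cite{bob}, \cite{dpw}. We begin with the surfaces of Smyth \cite{smy}, whose metric is radial, and follow them through all scales by means of a recurrence for Bessel functions. A comparable degeneration of radial solutions of finite Toda systems is analysed in \cite{nie}. Then we apply a dressing transformation (see \cite{bp}) given by a single polynomial. Its coefficients move the parameters $b$ of the successive layers in a triangular way, so that all of them can be prescribed. Theorem \ref{th2} is obtained by counting the zeros of a Fredholm determinant, whose order of vanishing is estimated in the manner of Segal and Wilson \cite{sw}.

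Section 2 sets up the representation and states two more precise results, Theorems \ref{main1} and \ref{main2}. The polynomial is chosen in Section 3. In Section 4 we compare the solutions with the bubbles, and in Section 5 we carry out the count of zeros. Section 6 deduces the results stated above. Appendices A and B contain the Bessel identities and a standard neck estimate.

\section{Preliminaries and statement of the main results}

We identify $\R^3$ with the traceless Hermitian $2\times2$ matrices. Then $\langle A,B\rangle=\frac12{\rm tr}(AB)$, which we extend complex bilinearly, and $A\wedge B=\frac1{2i}[A,B]$. We put
$$\sigma_1=\begin{pmatrix}0&1\\1&0\end{pmatrix},\quad\sigma_3=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad E_j=\begin{pmatrix}0&1\\0&0\end{pmatrix}\ (j\hbox{ odd}),\quad E_j=\begin{pmatrix}0&0\\1&0\end{pmatrix}\ (j\hbox{ even}).$$

Let $\cG$ be the group of smooth loops $\{|\la|=1\}\to SL(2,\C)$ whose diagonal entries are even and whose off-diagonal entries are odd in $\la$, with the $C^\infty$ topology. Let $\cU$ be the subgroup of $SU(2)$-valued loops, and let $\cP$ be the subgroup of loops that extend holomorphically to $|\la|<1$. Then $\cT=\cU\cap\cP$ consists of the constant diagonal matrices of $SU(2)$. Conjugation by $\sigma_1$ preserves these groups and exchanges $E_1$ and $E_2$.

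We shall use the Iwasawa decomposition (\cite[Theorem 8.1.1]{ps}, \cite{dpw}).

\begin{lemma}\label{iwa}
Every $\Phi\in\cG$ factors uniquely as $\Phi=FB$, with $F\in\cU$, $B\in\cP$ and $B(0)={\rm diag}(\rho,\rho^{-1})$, $\rho>0$. The factors depend smoothly on $\Phi$.
\end{lemma}

With this notation, define two smooth maps $\cG\to\R^3$ by
$$\cN(\Phi)=F\sigma_3F^{-1}\big|_{\la=1},\qquad\cX(\Phi)=(\la\partial_\la F)F^{-1}\big|_{\la=1}+\tfrac12\cN(\Phi).$$
Both depend only on the coset $\Phi\cP$, and $|\cN|=1$. For $U\in\cU$ we have, at $\la=1$,
\beq\label{equiv}
\cN(U\Phi)=U\cN(\Phi)U^{-1},\qquad\cX(U\Phi)=U\cX(\Phi)U^{-1}+(\la\partial_\la U)U^{-1}.
\eeq
So $\cU$ acts by rigid motions.

A \emph{frame} is a smooth map $F$ from a planar domain to $\cU$ such that
\beq\label{frame}
F^{-1}F_z=\la^{-1}(pE_1+qE_2)+d\sigma_3
\eeq
for some functions $p,q,d$ of $z$. The next proposition is classical (\cite{bob}, \cite{dpw}); we recall the computation in order to fix the constants.

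\begin{prop}\label{rep}
{\rm(i)} Let $F$ be a frame, $X=\cX(F)$, $N=\cN(F)$ and $\hat X=X-N$. Then $X$ and $\hat X$ are conformal solutions of the $H$-system, and
$$|\nabla X|^2=8|p|^2,\qquad|\nabla\hat X|^2=8|q|^2,\qquad\Delta X=-|\nabla X|^2N .$$
The function $\langle X_z,N_z\rangle=-2pq$ is holomorphic. If $p\not\equiv0$, then
\beq\label{gauss}
\Delta\log|p|^2\geq8(|q|^2-|p|^2)
\eeq
in the sense of distributions, with equality where $p\neq0$.

{\rm(ii)} If $\Phi(z)\in\cG$ is holomorphic and $\Phi^{-1}\Phi_z=\la^{-1}(aE_1+cE_2)$, then its unitary factor is a frame with $p=\rho^2a$ and $q=\rho^{-2}c$.

{\rm(iii)} Every nonconstant conformal solution on a disc is, up to a rigid motion, of the form $\cX(F)$, where $F$ is a frame equal to $I$ at a prescribed point.
\end{prop}

\begin{proof}
(i) By unitarity, $F^{-1}F_{\bar z}=-\la(\bar pE_2+\bar qE_1)-\bar d\sigma_3$. The compatibility of this equation with \eqref{frame} reads
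$$p_{\bar z}=2\bar dp,\qquad q_{\bar z}=-2\bar dq,\qquad d_{\bar z}+\bar d_z=|q|^2-|p|^2.$$
Hence $pq$ is holomorphic, $p$ is locally a holomorphic function times a nonvanishing one, and \eqref{gauss} holds. At $\la=1$ we compute
$$X_z=-2pFE_1F^{-1},\qquad\hat X_z=-2qFE_2F^{-1},\qquad X_{z\bar z}=-2|p|^2N,\qquad\hat X_{z\bar z}=2|q|^2N.$$
Since $X_x\wedge X_y=-[X_z,X_{\bar z}]=-4|p|^2N$ and $\hat X_x\wedge\hat X_y=4|q|^2N$, the remaining claims follow.

(ii) We have $F^{-1}F_{\bar z}=-B_{\bar z}B^{-1}$ and $F^{-1}F_z=B\Phi^{-1}\Phi_zB^{-1}-B_zB^{-1}$. By the first identity and unitarity, $F^{-1}F_z$ contains no positive power of $\la$. The second identity then gives \eqref{frame}.

(iii) The normal $N=-\Delta X/|\nabla X|^2$ extends across the branch points to a smooth harmonic map. Write $N=F_1\sigma_3F_1^{-1}$ with $F_1$ taking values in $SU(2)$, and define $p,q,d$ by \eqref{frame} for $F_1$ and $\la=1$. Harmonicity means that \eqref{frame} is integrable for every $\la$, and this yields $F$. By conformality $X_z=-2p'F_1E_1F_1^{-1}$ for some function $p'$. The normal component of the equation gives $p'\bar p=|p'|^2$. Thus $p'=p$, and $X-\cX(F)$ is constant.
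\end{proof}

We now define our solutions. Fix $k\geq1$ and let $L=2k-1$. For small $\e>0$ set
\beq\label{delta}
\al_j=2j-1,\qquad\de_0=0,\qquad\de_1=\e^{2L-1},\qquad\de_{j+1}^{\al_{j+1}}=\al_j\al_{j+1}\e^{-2}\de_j^{\al_j}\quad(j\geq1).
\eeq
Then $\de_j$ is a constant multiple of $\e^{2L/\al_j-1}$. Hence $\de_j/\de_{j+1}\to0$, $\de_L\to0$ and $\de_{L+1}\to\infty$ as $\e\to0$. Given an odd polynomial $P$, let
\beq\label{ansatz}
\Phi_\e(z)=g\exp\Big(\frac z\la\big(\e^{1-2L}E_1+\e^{1+2L}E_2\big)\Big),\qquad g=I+P(\la)E_2\in\cP .
\eeq
By Proposition \ref{rep}, $\cX(\Phi_\e)$ is a conformal solution on all of $\C$ with $pq=\e^2$. In particular it is an immersion, and it is real-analytic by elliptic regularity.

A chain is encoded by unit vectors $\nu_1,\dots,\nu_{2k}$ as follows. Put
\beq\label{chain}
\xi_k=0,\qquad O_i=\xi_i-\nu_{2i},\qquad\xi_{i-1}=O_i+\nu_{2i-1}\qquad(i=k,\dots,1),
\eeq
and let $S_i$ be the unit sphere with centre $O_i$. Every chain arises in this way: choose $\xi_0\in S_1$ and $\xi_i\in S_i\cap S_{i+1}$.

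\begin{thm}\label{main1}
Assume that the angle $\vartheta_j$ between $\nu_j$ and $\nu_{j+1}$ is nonzero for $j=1,\dots,L$. There are an odd polynomial $P$ and a rigid motion, both independent of $\e$, such that the image $X_\e$ of $\cX(\Phi_\e)$ under this motion has the following properties as $\e\to0$.
\begin{enumerate}
\item[(a)] For $i=1,\dots,k$ there is a conformal branched covering $\omega_i:\hat\C\to S_i$ of degree $4i-3$, with $\omega_i(0)=\xi_{i-1}$ and $\omega_i(\infty)=\xi_i$, such that $R_{\e,i}=X_\e-\omega_i(\cdot/\de_{2i-1})$ satisfies
$$|R_{\e,i}|+|z||\nabla R_{\e,i}|\le C\e^2|z|^2\qquad\hbox{for }\de_{2i-2}\le|z|\le\de_{2i}.$$
\item[(b)] $X_\e\to0$ in $C^\infty_{loc}(\C\setminus\{0\})$.
\item[(c)] For $j=1,\dots,L$ the normal $N_\e$ satisfies, locally uniformly in $\C\setminus\{0\}$,
$$\de_j^2|\nabla N_\e(\de_jz)|^2\to|z|^{2(\al_j-1)}\exp\big(w^{\al_j}_{d_j,b_j}(z)\big),$$
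where $d_j>0$ and $|b_j|=d_j^{\al_j}\cot(\vartheta_j/2)$.
\end{enumerate}
\end{thm}

For the lower bound we need the compact subgroups $\cK_j\subset\cU$ given by
$$\cK_j=\Big\{\begin{pmatrix}a&\la^{-1}b\\-\la\bar b&\bar a\end{pmatrix}:|a|^2+|b|^2=1\Big\}\quad(j\hbox{ odd}),\qquad\cK_j=\sigma_1\cK_1\sigma_1\quad(j\hbox{ even}).$$
Note that $\cK_1\cap\cK_2=\cT$. We write $B_R=\{|z|<R\}$.

\begin{thm}\label{main2}
Let $F_*$ be a product of factors taken alternately from $\cK_1\setminus\cT$ and $\cK_2\setminus\cT$, and suppose that $k\geq1$ of them belong to $\cK_1$. Let $F_n$ be frames on $\overline B_{R_n}$ such that $F_n(0)=I$,
$$\int_{\partial B_{R_n}}(|p_n|+|q_n|)\,ds\to0,\qquad F_n(z_n)\to F_*\ \hbox{ for some }z_n\in\partial B_{R_n}.$$
Then $\liminf_n\Area(\cX(F_n))\geq4\pi k(2k-1)$.
\end{thm}

We record one more fact about frames. Along an arc one can remove the diagonal term of $F^{-1}dF$ by multiplying $F$ on the right by a path in $\cT$. What remains is $\la^{-1}A-\la A^*$, where $A$ is off-diagonal with entries of modulus $|p|\,ds$ and $|q|\,ds$. If $q=0$ this lies in the Lie algebra of $\cK_1$, and if $p=0$ it lies in that of $\cK_2$. Gronwall's inequality, applied also to the derivatives in $\la$, gives the following.

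\begin{lemma}\label{transport}
Let $F_n$ be frames, and consider arcs from $z_n$ to $z_n'$ on which $\int(|p_n|+|q_n|)\,ds$ is bounded. If $\int|q_n|\,ds\to0$, then a subsequence of $F_n(z_n)^{-1}F_n(z_n')$ converges to an element of $\cK_1$. If $\int|p_n|\,ds\to0$, the same holds with $\cK_2$, and if both integrals tend to zero it holds with $\cT$.
\end{lemma}

Throughout, $C$ denotes a positive constant that does not depend on $\e$, $n$ or $z$.

\section{Choice of the parameters}

The purpose of this section is to describe the limiting curves in $\cG/\cP$ and to choose $P$. Set
$$n_j(\zeta)=I+\la^{-1}\zeta E_j,\qquad s_j=\la^{-1}E_j-\la E_{j+1}\in\cK_j,\qquad W_j=s_1\cdots s_j,\qquad W_0=I.$$
For $\zeta\neq0$ and odd $j$, multiplication shows that
\beq\label{flip}
n_j(\zeta)=s_j\,n_j(-1/\zeta)\,G(\zeta),\qquad G(\zeta)=\begin{pmatrix}1/\zeta&0\\\la&\zeta\end{pmatrix}\in\cP .
\eeq
For even $j$ the same holds with $\sigma_1G\sigma_1$. We therefore put $n_j(\infty)=s_j$, so that $\zeta\mapsto n_j(\zeta)\cP$ is continuous on $\hat\C$.

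\begin{lemma}\label{lines}
{\rm(i)} The map $\zeta\mapsto n_j(\zeta)\cP$ is a bijection from $\hat\C$ onto $\cK_j\cP/\cP$. For $U\in\cU$, the map $\zeta\mapsto\cN(Un_j(\zeta))$ is the inverse stereographic projection followed by an isometry of the unit sphere.

{\rm(ii)} For $B\in\cP$ we have $Bn_j(\zeta)\cP=n_j(\mu(\zeta))\cP$, where
$$\frac1{\mu(\zeta)}=\frac1{r^2\zeta}+\frac\beta r.$$
Here $(r,\beta)=(B_{11}(0),B_{21}'(0))$ for odd $j$, and $(r,\beta)=(B_{22}(0),B_{12}'(0))$ for even $j$.

{\rm(iii)} For every $h\in\cG$, the function $\cX-\cN$ is constant along $hn_j(\zeta)$ if $j$ is odd, and $\cX$ is constant along $hn_j(\zeta)$ if $j$ is even.
\end{lemma}

\begin{proof}
The unitary factor of $n_j(\zeta)$ is
$$F=(1+|\zeta|^2)^{-1/2}\big(I+\la^{-1}\zeta E_j-\la\bar\zeta E_{j+1}\big),$$
because $F^{-1}n_j(\zeta)$ is a polynomial in $\la$ with positive diagonal. Computing $F\sigma_3F^{-1}$ and using \eqref{equiv}, we get (i).

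For odd $j$, the only possible pole of $n_j(-\mu)Bn_j(\zeta)$ at $\la=0$ is a simple one in the upper right entry. Its residue is $r\zeta-\mu(\beta\zeta+1/r)$. This proves (ii) for all but finitely many $\zeta$, and hence for all $\zeta$ by continuity. The even case follows by conjugation.

Finally, $F(\la)=\la^{\mp\sigma_3/2}F(1)\la^{\pm\sigma_3/2}$, with the upper signs for odd $j$. Thus $(\la\partial_\la F)F^{-1}=\mp\frac12\sigma_3\pm\frac12\cN(F)$ at $\la=1$. This is (iii) for $h=I$. The general case follows from Lemma \ref{iwa}, (ii) and \eqref{equiv}.
\end{proof}

So a curve of odd type describes a unit sphere. Along a curve of even type the point $\cX$ stands still while the normal turns. The next proposition says that one polynomial controls all the turns.

\begin{prop}\label{choice}
Let $L\geq1$ and $k_j\in\cK_j\setminus\cT$ for $j=1,\dots,L$. Put $U_0=I$ and $U_j=k_1\cdots k_j$. There is an odd polynomial $P$ such that $g=I+PE_2$ satisfies
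\beq\label{curves}
gW_j\cP=U_j\cP,\qquad gW_{j-1}n_j(\zeta)\cP=U_{j-1}n_j(\mu_j(\zeta))\cP\qquad(j=1,\dots,L),
\eeq
where each $\mu_j$ is a M\"obius map with $\mu_j(0)=0$.
\end{prop}

\begin{proof}
Given $c_1,\dots,c_L\in\C$, define
$$P_{L+1}=0,\qquad P_j=c_j\la-\la^2P_{j+1},\qquad\ell_j=I+P_jE_{j+1}\in\cP,$$
and take $g=\ell_1$. Since $s_jE_js_j^{-1}=-\la^2E_{j+1}$, we have $\ell_js_j=(I+c_j\la E_{j+1})s_j\ell_{j+1}$. Hence
$$gW_j=g_j\ell_{j+1},\qquad\hbox{where }\ g_j=(I+c_1\la E_2)s_1\cdots(I+c_j\la E_{j+1})s_j,\quad g_0=I.$$
The loop $g_j$ depends only on $c_1,\dots,c_j$.

Suppose that $c_1,\dots,c_{j-1}$ have been chosen so that $g_{j-1}=U_{j-1}B$ with $B\in\cP$. Let $(r,\beta)$ be associated with $B$ as in Lemma \ref{lines}(ii). Then $gW_{j-1}=U_{j-1}B\ell_j$, and the pair associated with $B\ell_j$ is $(r,\beta+c_j/r)$. This gives the second identity in \eqref{curves}, with
\beq\label{moeb}
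\frac1{\mu_j(\zeta)}=\frac1{r^2\zeta}+\tau_j,\qquad\tau_j=\frac\beta r+\frac{c_j}{r^2}.
\eeq
By Lemma \ref{lines}(i), $k_j\cP=n_j(\zeta_*)\cP$ for some $\zeta_*\in\hat\C\setminus\{0\}$. Choose $c_j$ so that $\tau_j=1/\zeta_*$. Taking $\zeta=\infty$ we obtain $g_j\cP=gW_j\cP=U_j\cP$, whatever the later coefficients are. The induction is complete.
\end{proof}

\section{Estimate of the error term}

In this section we prove Theorem \ref{main1}. After a rotation we may assume that $\nu_1=\sigma_3$. By Lemma \ref{lines}(i) we can choose successively $k_j\in\cK_j$ with $\cN(U_j)=\nu_{j+1}$ for $j=1,\dots,L$. Since $\nu_{j+1}\neq\nu_j$, we have $k_j\notin\cT$. Let $g$ be given by Proposition \ref{choice}, and put
$$X_\e=\cX(\Phi_\e)-\cX(U_L),\qquad Y_j(\zeta)=\cX(gW_{j-1}n_j(\zeta))-\cX(U_L).$$
By Lemma \ref{lines} and \eqref{curves}, $Y_{2i}$ is constant, while $Y_{2i-1}$ maps $\hat\C$ conformally onto a unit sphere with outer normal $\nu_{2i-1}$ at $Y_{2i-1}(0)$ and $\nu_{2i}$ at $Y_{2i-1}(\infty)$. Moreover $Y_j(\infty)=Y_{j+1}(0)$ and $Y_L(\infty)=0$. Comparing with \eqref{chain}, we see that
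$$\omega_i(z)=Y_{2i-1}(z^{4i-3})$$
covers $S_i$ with degree $4i-3$, and that $\omega_i(0)=\xi_{i-1}$ and $\omega_i(\infty)=\xi_i$.

\medskip
\noindent{\em Step 1. A formula for $X_\e$ at each scale.}
Define
$$\zeta_j=(z/\de_j)^{\al_j},\qquad\eta_1=\e^{2L+1}z,\qquad\eta_{j+1}=-1/\zeta_j .$$
By \eqref{delta}, and since $2-\al_{j+1}=-\al_j$,
\beq\label{node}
\al_j(2-\al_j)\zeta_j\eta_j=\e^2z^2\qquad\hbox{for all }j\geq1 .
\eeq
Let $M_j:\C^2\to\cG$ be the maps of Lemma \ref{bessel}. Then $\Phi_\e=gM_1(\zeta_1,\eta_1)$. By \eqref{node}, part (iii) of that lemma can be applied repeatedly, and it gives
\beq\label{chart}
\Phi_\e(z)\cP=gW_{j-1}M_j(\zeta_j,\eta_j)\cP\qquad(z\neq0).
\eeq
Therefore $X_\e=f_j(\zeta_j,\eta_j)$, where
$$f_j(\zeta,\eta)=\cX(gW_{j-1}M_j(\zeta,\eta))-\cX(U_L)$$
is smooth on $\C^2$ and \emph{does not depend on} $\e$.

\medskip
\noindent{\em Step 2. Proof of {\rm(a)} and {\rm(b)}.}
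The function
$$h_j(\zeta,\eta)=f_j(\zeta,\eta)-f_j(\zeta,0)-f_j(0,\eta)+f_j(0,0)$$
is smooth and vanishes on both axes. Hence
$$|h_j|+|\zeta||\nabla_\zeta h_j|+|\eta||\nabla_\eta h_j|\le C|\zeta||\eta|\qquad\hbox{for }|\zeta|,|\eta|\le1 .$$
For $\de_{j-1}\le|z|\le\de_j$ we have $|\zeta_j|,|\eta_j|\le1$. Both $\zeta_j$ and $\eta_j$ are monomials in $z$, so \eqref{node} yields
\beq\label{err}
|h_j(\zeta_j,\eta_j)|+|z|\,\big|\nabla[h_j(\zeta_j,\eta_j)]\big|\le C\e^2|z|^2\qquad\hbox{for }\de_{j-1}\le|z|\le\de_j .
\eeq

Recall that $M_j(\zeta,0)=n_j(\zeta)$ and $M_j(0,\eta)=n_{j-1}(\eta)$. If $j=2i-1$, then $f_j(0,\cdot)$ is constant by Lemma \ref{lines}(iii), and $f_j(\zeta_j,0)=Y_j(\zeta_j)$. If $j=2i$, then $f_j(\cdot,0)$ is constant, and $f_j(0,\eta_j)=Y_{j-1}(\zeta_{j-1})$ by \eqref{flip}. In both cases $h_j(\zeta_j,\eta_j)=R_{\e,i}$, so \eqref{err} proves (a).

Next, $\zeta_{L+1}$ and $\eta_{L+1}$ are $O(\e)$ in $C^\infty_{loc}(\C\setminus\{0\})$, and $f_{L+1}(0,0)=0$. This proves (b).

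\medskip
\noindent{\em Step 3. Proof of {\rm(c)}.}
By \eqref{node}, $\eta_j(\de_jz)\to0$ in $C^\infty_{loc}(\C\setminus\{0\})$. Hence \eqref{chart} and \eqref{curves} give
$$N_\e(\de_jz)\to\cN\big(U_{j-1}n_j(\mu_j(z^{\al_j}))\big)\qquad\hbox{in }C^\infty_{loc}(\C\setminus\{0\}).$$
With the notation of \eqref{moeb} and $A=(1+|\tau_j|^2)r^2$, we compute
$$\frac{|\mu_j'(\zeta)|}{1+|\mu_j(\zeta)|^2}=\frac{|A|}{1+|A\zeta+\bar\tau_j|^2}.$$
The inverse stereographic projection has energy density $8(1+|\zeta|^2)^{-2}$. So the limit in (c) holds with $d_j^{\al_j}=1/|A|$ and $b_j=-\bar\tau_j/A$. Finally $1/|\tau_j|=|\mu_j(\infty)|=\tan(\vartheta_j/2)$, which completes the proof. \qed

\section{The lower bound: a zero-counting argument}

This section contains the proof of Theorem \ref{main2}. In $L^2(\{|\la|=1\},\C^2)$ consider the orthonormal vectors
$$e_m=\la^m\begin{pmatrix}0\\1\end{pmatrix}\quad(m\hbox{ even}),\qquad e_m=\la^m\begin{pmatrix}1\\0\end{pmatrix}\quad(m\hbox{ odd}),$$
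and let $H$ be their closed span. For $\cI\subset\Z$, let $H_\cI$ be the closed span of the $e_m$ with $m\in\cI$, and let $\Pi_\cI$ be the orthogonal projection onto it. We use the subscript $+$ for $\cI=\N=\{0,1,\dots\}$ and the subscript $-$ for its complement.

The group $\cG$ acts on $H$ by multiplication, and $\cU$ acts unitarily. The elements of $\cP$ are triangular with nonzero diagonal, and $H_+$ is preserved by both $\cP$ and $\cK_2$. For $\Phi\in\cG$ the operator $\Pi_-\Phi\Pi_+$ is of trace class, with trace norm controlled by the $C^3$ norm of $\Phi$.

\medskip
\noindent{\em Step 1. Definition of the determinant.}
Up to signs, $s_1$ exchanges $e_{2m}$ with $e_{2m-1}$, and $s_2$ exchanges $e_{2m}$ with $e_{2m+1}$. Suppose that the first factor of $F_*$ lies in $\cK_1$. Proposition \ref{choice} gives $g\in\cP$ such that $F_*H_+=g(s_1s_2)^kH_+=gH_\cI$, where
$$\cI\setminus\N=\{-1,-3,\dots,1-2k\},\qquad\N\setminus\cI=\{0,2,\dots,2k-2\}.$$
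If the first factor lies in $\cK_2$, we apply the proposition after conjugating by $\sigma_1$. Then $F_*H_+=g(s_2s_1)^kH_+=gH_\cI$ with $g\in\cP$ and
$$\cI\setminus\N=\{-2,-4,\dots,-2k\},\qquad\N\setminus\cI=\{1,3,\dots,2k-1\}.$$
In both cases
\beq\label{level}
\Lambda:=\sum_{m\in\N\setminus\cI}m-\sum_{l\in\cI\setminus\N}l=k(2k\mp1)\geq k(2k-1).
\eeq

For $F\in\cU$ let $T_F=\Pi_\cI F:H_+\to H_\cI$. The operator $T_F^*T_F-1$ is of trace class, so we may define
$$\Theta(F)=\det(T_F^*T_F).$$
This is a smooth function of $F$ in the $C^3$ norm, and it is invariant under right multiplication by $\cT$. Since $g$ is triangular and $\cI$ is bounded below, $\Pi_\cI$ is injective on $gH_\cI$. Hence $T_{F_*}$ is injective and
\beq\label{pos}
\Theta(F_*)>0 .
\eeq

\medskip
\noindent{\em Step 2. Let $F$ be a frame on a disc with $F(0)=I$ and $\Theta(F)\not\equiv0$. We show that}
\beq\label{PL}
\Delta\log\Theta(F)=4\pi\sum_am_a\,\de_a-4|p|^2,
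\eeq
{\em where $\de_a$ is the Dirac mass at $a$, the sum runs over the zeros of $\Theta(F)$, and the $m_a$ are positive integers.}

Fix $z_1$, and put $F_1=F(z_1)$ and $G=F_1^{-1}F$. For $z$ near $z_1$, the space $GH_+$ is the graph of the trace class operator
$$Z=(\Pi_-G|_{H_+})(\Pi_+G|_{H_+})^{-1}:H_+\to H_- .$$
It depends holomorphically on $z$, because $F^{-1}F_{\bar z}$ preserves $H_+$. Also $Z(z_1)=0$. By \eqref{frame}, $Z'(z_1)$ sends $e_0$ to $p(z_1)e_{-1}$ and annihilates the other $e_m$.

The operator $T_{F_1}$ is Fredholm. Its index is zero, since this is so at $F=I$. By the polar decomposition there is a unitary $V:H_+\to H_\cI$ such that $V^{-1}T_{F_1}-1$ is of trace class. Now $F|_{H_+}$ and $F_1(1+Z)(1+Z^*Z)^{-1/2}$ are isometries with the same range. Therefore
\beq\label{tau}
\Theta(F)=\frac{|\tau|^2}{\det(1+Z^*Z)},\qquad\tau=\det\big(V^{-1}\Pi_\cI F_1(1+Z)\big),
\eeq
and $\tau$ is holomorphic. At $z_1$ we have
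$$\Delta\log\det(1+Z^*Z)=4\,{\rm tr}(Z'^*Z')=4|p|^2.$$
As $z_1$ is arbitrary, \eqref{PL} follows, $m_a$ being the order of $\tau$ at $a$.

\medskip
\noindent{\em Step 3. We show that $m_0\geq\Lambda$.}
Take $z_1=0$, so that $F_1=I$. In \eqref{tau} we may then let $V$ be a bijection of the bases that fixes $e_m$ for $m\in\N\cap\cI$. This gives
$$\tau=\pm\det(Z_{lm})_{l\in\cI\setminus\N,\ m\in\N\setminus\cI},\qquad Z_{lm}=(Ze_m,e_l)_H .$$
The form $F^{-1}dF$ involves only $\la^{-1}$, $1$ and $\la$. So the Taylor coefficients of order $j$ of $F$ at $0$ are matrices whose $(l,m)$ entry vanishes for $|l-m|>j$. This property is preserved by compressions, products and inverses. Hence $Z_{lm}=O(|z|^{m-l})$. By \eqref{level}, every term of the determinant is $O(|z|^\Lambda)$.

\medskip
\noindent{\em Step 4. Conclusion.}
By Lemma \ref{transport}, $F_n$ approaches $F_*\cT$ uniformly on $\partial B_{R_n}$. In view of \eqref{pos} and the $\cT$-invariance of $\Theta$, for large $n$ we have
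$$\Theta(F_n)\geq C^{-1},\qquad|\nabla\Theta(F_n)|\le C(|p_n|+|q_n|)\qquad\hbox{on }\partial B_{R_n}.$$
Integrating \eqref{PL} and using Step 3, we obtain
$$\Area(\cX(F_n))=4\int_{B_{R_n}}|p_n|^2\geq4\pi\Lambda-C\int_{\partial B_{R_n}}(|p_n|+|q_n|)\,ds .$$
The theorem now follows from \eqref{level}. \qed

\section{Proof of Theorems \ref{th1} and \ref{th2}}

\subsection*{Proof of Theorem \ref{th1} and Corollary \ref{cor1}}
Let $X_\e$ be as in Theorem \ref{main1} and fix $R>0$. The sets
$$\de_{2i-1}^{-1}\big(B_R\cap\{\de_{2i-2}\le|z|\le\de_{2i}\}\big)$$
exhaust $\C\setminus\{0\}$ as $\e\to0$. Hence property (a) gives
\beq\label{conv}
X_\e(\overline B_R)\to\bigcup_{i=1}^kS_i,\qquad\Area(X_\e|_{B_R})\to4\pi\sum_{i=1}^k(4i-3)=4\pi k(2k-1).
\eeq

\medskip
\noindent{\em Step 1. For small $\e$, the map $X_\e$ is injective on almost every circle contained in $B_2$.}
Write $X=X_\e$. The set
$$\mathcal Z=\{(z,z')\in B_2\times B_2:z\neq z',\ X(z)=X(z')\}$$
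is real-analytic, so it is a countable union of submanifolds. We claim that all of them have dimension at most one.

Otherwise, since $X$ is an immersion, $\mathcal Z$ contains the graph of a local diffeomorphism $\phi$ with $X\circ\phi=X$. By \eqref{conf}, $\phi$ is conformal or anticonformal, and so it preserves $N=-\Delta X/|\nabla X|^2$. Since $X_x\wedge X_y$ is a negative multiple of $N$, the map $\phi$ is holomorphic. From $\langle X_z,N_z\rangle=-2\e^2$ we get $(\phi')^2=1$. By analyticity, $X(\pm z+c)=X(z)$ on all of $\C$ for some $c$.

The minus sign would give $dX(c/2)=0$, which is impossible. With the plus sign we have $0<|c|<4$, so $X$ has a period $c'$ with $4\le|c'|\le8$. Then $X(B_2)\subset X(\{2\le|z|\le10\})$. For small $\e$ this contradicts (b) and \eqref{conv}, and the claim is proved.

The circles through two given points form a one-parameter family. Thus the circles that contain a pair of $\mathcal Z$ form a countable union of smooth images of manifolds of dimension at most two. This is a null set in the three-dimensional space of circles.

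\medskip
\noindent{\em Step 2. A diagonal argument.}
Let $\nu_1,\dots,\nu_{2k}$ encode the given chain. Consecutive vectors may coincide, so we choose unit vectors $\nu_j^n\to\nu_j$ with $\nu_j^n\neq\nu_{j+1}^n$. The corresponding unions of spheres $\cS^n$ converge to $\cS$.

Apply Theorem \ref{main1} to $(\nu_j^n)$, and let $\tilde X_n$ be the solution with $\e=\e_n$. We take $\e_n$ so small that Step 1 applies, that the $C^n$ norm of $\tilde X_n$ on $\{1/n\le|z|\le n\}$ is at most $1/n$, and that both limits in \eqref{conv} are reached within $1/n$ for $R=1/n$ and for $R=n$.

Then $\tilde X_n\to0$ in $C^\infty_{loc}(\C\setminus\{0\})$. Moreover, on any sequence of domains lying between two fixed discs centred at $0$, the images converge to $\cS$ and the areas converge to $4\pi k(2k-1)$. The maps $\tilde X_n(\cdot-z_0)$ prove Corollary \ref{cor1}.

Finally, by Step 1 there are $c_n\to0$ and $r_n\to1$ such that $\tilde X_n$ is injective on $\{|z-c_n|=r_n\}$. The maps $X_n(z)=\tilde X_n(c_n+r_nz)$ satisfy (i)--(iii). \qed

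\subsection*{Proof of Theorem \ref{th2}}
Let $\cS$ be the limit configuration. We pass to a subsequence along which the areas converge to their lower limit, and we take further subsequences without mention. Choose a sphere $S_*$ of $\cS$ such that every chain in $\cS$ starting from $S_*$ has at least $k$ members. Choose a point $\xi_*\in S_*\setminus\{0\}$ that lies on no other sphere of $\cS$, and points $z_n$ with $X_n(z_n)\to\xi_*$.

\medskip
\noindent{\em Step 1. Rescaling.}
Since $\xi_*\neq0$, it follows from \eqref{BC} that $(z_n-a_n^l)/\epsilon_n^l$ is bounded for some $l$. Among these indices take the one with the largest scale, and set
$$Y_n(z)=X_n(z_n+\epsilon_n^lz).$$
The domains of $Y_n$ exhaust $\C$, and $Y_n(0)\to\xi_*$. Outside a finite set, $Y_n$ converges smoothly to a branched covering $\omega$ of a sphere, with $\omega(\infty)=0$.

After applying a convergent sequence of rotations, Proposition \ref{rep}(iii) gives frames $F_n$ with $F_n(0)=I$ and $Y_n=\cX(F_n)+v_n$, where $v_n\to v$. Let $\hat Y_n=Y_n-\cN(F_n)$.

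Fix $R>1$ such that the finite set above and the finite branch points of $\omega$ lie in $B_{R/2}$. In $C^\infty_{loc}(\{|z|\geq R\})$ the maps $\hat Y_n$ converge to a constant, namely the centre of the sphere covered by $\omega$. By the maximum principle,
\beq\label{hopf}
p_nq_n\to0\quad\hbox{uniformly in }B_{2R}.
\eeq
Integrating \eqref{gauss} we get
$$8\int_{B_{2R}}|q_n|^2\le8\int_{B_{2R}}|p_n|^2+\int_{\partial B_{2R}}\partial_r\log|p_n|^2\,ds\le C.$$
So both $Y_n$ and $\hat Y_n$ have bounded energy in $B_{2R}$.

Since $|\nabla\omega|=O(|z|^{-2})$, we can choose $R_n\to\infty$ so slowly that $Y_n\to0$ on $\partial B_{R_n}$ and
\beq\label{tail}
|p_n|\le C|z|^{-2},\qquad|q_n|\le o(1)|z|^{-2}\qquad\hbox{for }R\le|z|\le R_n .
\eeq

\medskip
\noindent{\em Step 2. The limit of the frames along a ray.}
Apply Lemma \ref{neck} to $Y_n$ and $\hat Y_n$. It provides radii $r_n^1,\dots,r_n^J$ and an angle $\theta$. Cut the segment from $0$ to $R_ne^{i\theta}$ at the radii $(r_n^jr_n^{j+1})^{1/2}$. This gives $J$ arcs, and $\int(|p_n|+|q_n|)\,ds$ is bounded on each of them by \eqref{decay} and \eqref{tail}.

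Let $Y^j$ and $\hat Y^j$ be the limits of $Y_n(r_n^j\cdot)$ and $\hat Y_n(r_n^j\cdot)$. By \eqref{hopf}, $|\nabla Y^j||\nabla\hat Y^j|=0$. Both maps are real-analytic on a connected set, so one of them is constant. Using \eqref{decay}, \eqref{tail} and dominated convergence, we are left with two cases.
\begin{itemize}
\item $Y^j$ is constant. Then $\int|p_n|\,ds\to0$ on the $j$-th arc.
\item $Y^j$ is not constant. Then $\int|q_n|\,ds\to0$ on the $j$-th arc, and $Y^j$ covers an open subset of the unit sphere centred at the constant $\hat Y^j$. This sphere must be one of the spheres of $\cS$.
\end{itemize}
By Lemma \ref{transport},
$$F_n(R_ne^{i\theta})\to F_*=k_1\cdots k_J,$$
where $k_j\in\cK_2$ in the first case and $k_j\in\cK_1$ in the second. In the second case, Lemma \ref{lines} identifies the sphere just found with
\beq\label{sph}
\cX(k_1\cdots k_{j-1}\cK_1)+v .
\eeq
Moreover $\cX(I)+v=\xi_*$ and $\cX(F_*)+v=0$.

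\medskip
\noindent{\em Step 3. Conclusion.}
We simplify the product by repeating two operations: absorbing a factor that lies in $\cT$ into a neighbour, and merging two adjacent factors of the same group. Neither operation creates a new coset in \eqref{sph}. Since $\xi_*\neq0$, we have $F_*\notin\cK_2$. We therefore end with a product of factors taken alternately from $\cK_1\setminus\cT$ and $\cK_2\setminus\cT$, of which $k'\geq1$ belong to $\cK_1$.

The factors in $\cK_2$ do not move the point $\cX$. Hence the $k'$ spheres \eqref{sph} form a chain of spheres of $\cS$, and the first of them contains $\xi_*$. That sphere is $S_*$, so $k'\geq k$. By \eqref{tail}, Theorem \ref{main2} applies on $B_{R_n}$, and we conclude that
$$\lim_n\Area(X_n)\geq4\pi k'(2k'-1)\geq4\pi k(2k-1).$$
\qed

\appendix
\section{}

Here we construct the maps $M_j$ used in Section 4. For an odd integer $m$, positive or negative, consider the entire function
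$$J_m(t)=1+\sum_{n\geq1}\frac{t^n}{2^n\,n!\;m(m+2)\cdots(m+2n-2)}.$$
It is a normalized Bessel function of half-integer order. In particular $J_1(t^2)=\cosh t$ and $J_3(t^2)=t^{-1}\sinh t$. Comparing coefficients, we find
\beq\label{rec}
J_m-J_{m+2}=\frac t{m(m+2)}J_{m+4}.
\eeq
For odd $j$ define
$$M_j(\zeta,\eta)=\begin{pmatrix}J_{\al}(t)&\la^{-1}\zeta J_{\al+2}(t)\\\la^{-1}\eta J_{4-\al}(t)&J_{2-\al}(t)\end{pmatrix},\qquad\al=\al_j,\quad t=\frac{\al(2-\al)\zeta\eta}{\la^2}.$$
For even $j$, let $M_j$ be the conjugate of the same expression by $\sigma_1$.

\begin{lemma}\label{bessel}
Each $M_j$ is a smooth map from $\C^2$ to $\cG$, and the following hold.
\begin{enumerate}
\item[(i)] $M_1(\zeta,\eta)=\exp\big(\la^{-1}(\zeta E_1+\eta E_2)\big)$.
\item[(ii)] $M_j(\zeta,0)=n_j(\zeta)$ and $M_j(0,\eta)=n_{j-1}(\eta)$.
\item[(iii)] If $\zeta\neq0$ and $\al_j\al_{j+1}\zeta'/\zeta=\al_j(2-\al_j)\zeta\eta$, then
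$$M_j(\zeta,\eta)\in s_jM_{j+1}(\zeta',-1/\zeta)\,\cP.$$
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (i) and (ii) are immediate. By conjugation it suffices to prove (iii) for odd $j$. Let $G(\zeta)$ be as in \eqref{flip}. Using \eqref{rec} with $m=\al$ and with $m=-\al$, we get
$$M_j(\zeta,\eta)G(\zeta)^{-1}=\begin{pmatrix}\dfrac{\zeta t}{\al(\al+2)}J_{\al+4}&\la^{-1}J_{\al+2}\\[8pt]-\la J_{-\al}&\zeta^{-1}J_{2-\al}\end{pmatrix}=s_j\begin{pmatrix}J_{-\al}&-\la^{-1}\zeta^{-1}J_{2-\al}\\\la^{-1}\zeta'J_{\al+4}&J_{\al+2}\end{pmatrix}.$$
The last matrix is $M_{j+1}(\zeta',-1/\zeta)$, because $\al_{j+1}=\al+2$ and the value of $t$ is unchanged. This proves (iii).

The points $(\zeta',-1/\zeta)$ obtained in this way are dense in $\C^2$. Hence the same identity shows, by induction from (i), that $\det M_j=1$.
\end{proof}

\section{}

We recall the neck analysis used in Section 6. The argument is the usual one for harmonic maps, see \cite{par}.

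\begin{lemma}\label{neck}
Let $R>1$, and let $Y_n$, $\hat Y_n$ be uniformly bounded conformal solutions of the $H$-system in $B_{2R}$ with bounded energy. Along a subsequence there are an angle $\theta$ and radii $r_n^1<\dots<r_n^J=1$, with $r_n^j/r_n^{j+1}\to0$, such that the following holds. For each $j$, the maps $Y_n(r_n^j\cdot)$ and $\hat Y_n(r_n^j\cdot)$ converge smoothly on compact subsets of $\C\setminus\{0\}$ (of $B_{2R}\setminus\{0\}$ if $j=J$), away from a finite set that does not meet the ray $\arg z=\theta$. On this ray, for $0<|z|\le R$,
\beq\label{decay}
|z|\big(|\nabla Y_n|+|\nabla\hat Y_n|\big)\le C\sum_{j=1}^J\min\Big\{\frac{|z|}{r_n^j},\frac{r_n^j}{|z|}\Big\}^{1/2}.
\eeq
\end{lemma}

\begin{proof}
We work on the cylinder $z=e^{t+i\varphi}$. Recall the small energy estimate: if the energy of a solution in a disc of radius $r$ is below a universal constant, then $r^2|\nabla Y|^2$ at the centre is at most $C$ times that energy. Higher derivatives are then controlled as well.

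Fix a small $\epsilon_0>0$. Only a bounded number of the pieces $[m,m+1]\times S^1$, $m\in\Z$, carry energy larger than $\epsilon_0$ for $Y_n$ or $\hat Y_n$. Along a subsequence, they stay within bounded distance of finitely many sequences $t_n^j=\log r_n^j$ whose mutual distances diverge. We may take $t_n^J=0$.

Around each $t_n^j$, the small energy estimate gives smooth convergence away from finitely many points. Choose $\theta$ so that the ray avoids these points. Then \eqref{decay} holds at bounded distance from the $t_n^j$.

On each remaining interval $[t_1,t_2]$ the gradient of $Y=Y_n$ is at most $1/4$, provided that $\epsilon_0$ is small. Let $f(t)=\int_{S^1}|Y_\varphi|^2\,d\varphi$. By conformality $|\Delta Y|=2|Y_\varphi|^2$. Wirtinger's inequality then gives
$$f''=2\int_{S^1}\big(|Y_{t\varphi}|^2+|Y_{\varphi\varphi}|^2-\langle Y_{\varphi\varphi},\Delta Y\rangle\big)\,d\varphi\geq\int_{S^1}|Y_{\varphi\varphi}|^2\,d\varphi\geq f.$$
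Hence $f(t)\le C(e^{t_1-t}+e^{t-t_2})$, where the first term is absent if $t_1=-\infty$. Since $|\nabla Y|^2=2|Y_\varphi|^2$, the small energy estimate turns this into \eqref{decay}. The same argument applies to $\hat Y_n$.
\end{proof}

\end{document}
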